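\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\kb}{\overline{\Bbbk}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\mat}[1]{\operatorname{M}_{#1}(\kk)}
\newcommand{\df}[1]{\textbf{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}

\title{Factoring noncommutative polynomials in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The factors of a noncommutative polynomial $f$ can be read from a block triangular form of a linear pencil realizing $f^{-1}$. However, the pencil may be exponentially larger than a circuit for $f$, and triangularizing a general pencil over $\Q$ is at least as hard as factoring squarefree integers. This paper overcomes both obstacles. For $f$ of degree $n$, the pencil is condensed to an explicit algebra of $n^2\times n^2$ matrices whose invariant subspaces correspond bijectively to the right factors of $f$. As a consequence, noncommutative formulas and branching programs over $\Q$ can be factored into irreducibles in deterministic polynomial time. Circuits and black boxes of polynomial degree can be factored in randomized polynomial time over $\Q$ and over finite fields. This answers two questions of Arvind and Joglekar. For circuits over $\Q$, derandomizing factorization is equivalent to derandomizing identity testing. Finally, over any field, all factors of a small formula, branching program or low-degree circuit have small representations of the same kind.
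\end{abstract}

\maketitle

\section{Introduction}

Efficient polynomial factorization is a central achievement of computational algebra. In one variable it goes back to Berlekamp \cite{Ber70} for finite fields and to Lenstra, Lenstra and Lov\'asz \cite{LLL82} for $\Q$. In many commuting variables, Kaltofen \cite{Kal89} showed that an arithmetic circuit of polynomial degree can be factored in randomized polynomial time. The same holds for black boxes \cite{KT90}, and over $\Q$ randomness is needed only for testing identities \cite{KSS15}.

In freely noncommuting variables, the irreducible factors of a polynomial describe the components of its singularity set on matrices \cite{HKV18}, and they govern the convexity of the associated matrix inequality \cite{HKMV21}. The structure theory is due to Cohn \cite{Coh06}. Factorizations are no longer unique, as $x(1+yx)=(1+xy)x$ shows, and much less is known about computing them. The procedures in \cite{Car10,BHL17,Sch19} solve systems of polynomial equations and come with no polynomial time bound. Arvind, Joglekar and Rattan \cite{AJR18} gave efficient algorithms for homogeneous and for multilinear polynomials. The strongest general result we know of is that of Arvind and Joglekar \cite{AJ22}: a formula over a finite field can be factored in randomized polynomial time, with the factors returned as branching programs. Two problems are posed in \cite[Section 6]{AJ22}. The first is to factor formulas over $\Q$. The second is to factor circuits, for which no nontrivial complexity bound was known. This paper solves both.

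We start from the method of Helton, Klep, McCullough and Vol\v{c}i\v{c} \cite{HKMV21}, who study $f$ by block triangularizing the pencil in a minimal realization of $f^{-1}$. Over $\mathbb C$, and for $f(0)=1$, this pencil is irreducible exactly when $f$ is \cite[Proposition 2.7]{HKMV21}; see also \cite{HKV18}, and \cite{BGKR08} for one variable. The method cannot be applied directly to either problem. The pencil can be exponentially larger than a circuit for $f$. Over $\Q$, factoring even $4\times4$ pencils is at least as hard as factoring squarefree integers \cite{AJ23}. We show that the triangular forms of the pencil are determined by a small piece of it that can be computed from $f$ alone, and that this piece never has the repeated constituents responsible for the hardness.

Subsection \ref{ssec:defs} fixes the terminology. The results are in Subsection \ref{ssec:main}, and Subsection \ref{ssec:guide} locates their proofs.

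\subsection{Definitions}\label{ssec:defs}
Let $\kk$ be a field with algebraic closure $\kb$, and let $R=\kk\langle x_1,\dots,x_g\rangle$ be the free algebra. For $f\in R$ we write $f_u$ for the coefficient of the word $u$, and $f_{(d)}$ for the homogeneous part of degree $d$. If $f=pqr$, then $q$ is a \df{factor} and $r$ is a \df{right factor} of $f$. An \df{atom} is a nonconstant polynomial that is not a product of two nonconstant ones. A \df{complete factorization} expresses $f$ as a scalar times a product of atoms.

We consider five input \df{formats}. A \df{list} enumerates the nonzero terms of $f$. A \df{circuit} is a directed acyclic graph whose leaves are variables or scalars, and whose other nodes are sums or ordered products of two earlier nodes. Its size is the number of nodes, and it is a \df{formula} if the graph is a tree. A \df{branching program} is a product of matrices with affine linear entries, the first a row and the last a column. Its size is the total number of entries. A \df{black box} returns $f(X)$ for any given $m$ and $X\in\mat m^g$.

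Algorithms are over $\Q$ or a finite field. \df{Polynomial time} means that the number of bit operations is polynomial in the length of the input, in $g$, in a given bound $n$ on $\deg f$, and in a parameter $\beta$. For a finite field, $\beta=\log|\kk|$. For $\kk=\Q$, we are given $\beta$ and a positive integer $\kappa<2^\beta$ such that $\kappa f$ has integer coefficients of absolute value less than $2^\beta$. For lists, formulas and branching programs these data can be read from the input, with $n$ and $\beta$ polynomial in its length. For circuits, repeated squaring can make $n$ and $\beta$ exponentially large, so they are separate parameters, as in the commutative theory.

Suppose $\deg f=n\ge1$. A \df{regular pair} of size $N$ for $f$ consists of $B,C\in\mat N^g$ such that $f(B)$ and $f_{(n)}(C)$ are invertible. If $|\kk|>n^3$, there is one of size $n$ (Lemma \ref{l:pair}). For $p\in R$ and $E_1,\dots,E_d\in\mat N^g$, let $p^{[d]}(E_1,\dots,E_d)$ be the upper right $N\times N$ block of $p$ evaluated at the tuple
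\begin{equation}\label{e:bidiag}
\begin{pmatrix}B&E_1&&\\&B&\ddots&\\&&\ddots&E_d\\&&&B\end{pmatrix}.
\end{equation}
Form the $nN\times nN$ companion matrix
\[
K(E_1,\dots,E_n)=\begin{pmatrix}F_1&\cdots&F_{n-1}&F_n\\ I&&&0\\&\ddots&&\vdots\\&&I&0\end{pmatrix},
\qquad F_d=-f(B)^{-1}f^{[d]}(E_1,\dots,E_d).
\]
The matrix $K_C=K(C,\dots,C)$ is invertible, because $f^{[n]}(C,\dots,C)=f_{(n)}(C)$. Given $m\ge n-1$ and $E_1,\dots,E_m$, set $E_i=C$ for all other $i\in\Z$ and define the \df{transfer matrix}
\begin{equation}\label{e:T}
T(E_1,\dots,E_m)=K_{2-n}K_{3-n}\cdots K_m,\qquad K_i=K(E_i,\dots,E_{i+n-1}).
\end{equation}
The \df{transfer algebra} $\cT\subseteq\mat{nN}$ is the unital algebra generated by $K_C$ and the transfer matrices with exactly $n$ arguments.

\subsection{Main results}\label{ssec:main}
The first theorem describes all right factors of $f$ through matrices whose size does not depend on the number of variables or on the size of a realization.

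\begin{thm}\label{t:lattice}
Let $\kk$ be any field, let $f\in R$ have degree $n\ge1$, and let $\cT$ be the transfer algebra of a regular pair of size $N$. There is a bijection $h\mapsto U_h$ from the right factors of $f$, taken up to nonzero scalars, onto the $\cT$-invariant subspaces of $\kk^{nN}$. It satisfies
\[
\dim U_h=N\deg h,\qquad\quad U_h\subseteq U_{h'}\iff h'\in Rh.
\]
In particular, $f$ is an atom if and only if $\cT$ acts irreducibly, and $f$ is an atom over $\kb$ if and only if $\cT=\mat{nN}$.
\end{thm}

\begin{proof} See Subsection \ref{ssec:pf}. \end{proof}

The space $\kk^{nN}$ plays the role of the invertible part in the Fitting decomposition of one matrix built from the realization of $f^{-1}$. Passing to such a part is known in representation theory as condensation \cite[Section 6.2]{Gre80}, \cite{LMR94}. What is specific to our setting is that the condensed module loses no factor, and that its algebra has generators computable without the realization.

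\begin{thm}\label{t:algo}
Let $\kk$ be $\Q$ or a finite field, and let a nonzero $f\in R$ be given in any of the five formats. A complete factorization of $f$, with the atoms in the same format, can be computed in deterministic polynomial time using two subroutines:
\begin{enumerate}[label={\rm(\roman*)}]
\item a test of whether a polynomial in that format is zero (for lists and formulas, a test for branching programs);
\item factorization of univariate polynomials over $\kk$.
\end{enumerate}
\end{thm}

\begin{proof} See Subsection \ref{ssec:algo}, and Appendix \ref{s:small} for small fields. \end{proof}

Items (1) and (2) of the next corollary answer the two questions in \cite{AJ22}. Item (2) is the free analog of \cite{Kal89,KT90}, and item (3) is that of \cite{KSS15}.

\begin{cor}\label{c:main}
\mbox{}
\begin{enumerate}[label={\rm(\arabic*)}]
\item Lists, formulas and branching programs over $\Q$ can be completely factored in deterministic polynomial time. The same holds over finite fields if the time may also depend polynomially on the characteristic.
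\item Circuits and black boxes over $\Q$ or a finite field can be completely factored in randomized polynomial time with bounded error.
\item Circuits over $\Q$ can be completely factored in deterministic polynomial time if and only if they can be tested for being zero in deterministic polynomial time.
\end{enumerate}
\end{cor}

\begin{proof} See Subsection \ref{ssec:cor}. \end{proof}

Theorem \ref{t:algo} implies that the factors have small representations. This holds over every field, for the following reason.

\begin{thm}\label{t:closure}
Let $\kk$ be any field, and let $q$ be a factor of a nonzero $f\in R$ of degree $n$. Up to a nonzero scalar, $q$ is an entry of $f(Y_1,\dots,Y_g)$, where $Y_j$ is a matrix of size at most $n+1$ with one entry equal to $x_j$ and all others in $\kk$. Moreover:
\begin{enumerate}[label={\rm(\arabic*)}]
\item if $f$ has a circuit, or a branching program, of size $s$, then $q$ has one of size $O((n+1)^3s)$;
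\item if $f$ has a formula of size $s$, then $q$ has one of size $O(s^3)$;
\item every word occurring in $q$ is a contiguous subword of a word occurring in $f$.
\end{enumerate}
\end{thm}

\begin{proof} See Section \ref{s:closure}. \end{proof}

\subsection{Reader's guide}\label{ssec:guide}
Section \ref{s:prelim} collects facts about right factors and realizations. Theorem \ref{t:closure} is proved in Section \ref{s:closure}. Section \ref{s:main} proves Theorem \ref{t:lattice} and turns it into an algorithm. The examples in Section \ref{s:exa} show the role of each ingredient. Appendix \ref{s:small} treats fields with at most $n^3$ elements.

\section{Preliminaries}\label{s:prelim}

We use two theorems on free algebras \cite[Sections 2.5 and 7.5]{Coh06}: every left ideal of $R$ is a free module, and $R$ embeds in a skew field. By the second, the rank of a free $R$-module is well defined. It follows that
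\begin{equation}\label{e:bezout}
Rh\cap Rh'\ne0\quad\Longrightarrow\quad Rh+Rh'\text{ is a principal left ideal}.
\end{equation}
Indeed, the surjection $Rh\oplus Rh'\to Rh+Rh'$ splits, and its kernel is isomorphic to $Rh\cap Rh'$. So the ranks of these two nonzero left ideals add up to $2$.

\subsection{Top words and regular pairs}
Let $\deg f=n\ge1$. A \df{top word} of $f$ is a word $\omega$ of length $n$ with $f_\omega\ne0$. We fix one and scale $f$ so that $f_\omega=1$.

Suppose $f=ph$ with $\deg h=e$, and write $\omega=uv$ with $|v|=e$. Since $f_{(n)}=p_{(n-e)}h_{(e)}$, we have $p_uh_v=1$. We call $h$ \df{normalized} if $h_v=1$. In that case $p_u=1$, and
\begin{equation}\label{e:top}
h_{(e)}=\sum_{|w|=e}f_{uw}\,w.
\end{equation}
Thus the leading part of a normalized right factor depends only on its degree.

The next lemma is known. It is closely tied to the Bergman--Cohn theorem that factor lattices in $R$ are distributive \cite[Chapter 4]{Coh06}, and the geometric argument is in the spirit of \cite{BHL17}.

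\begin{lem}\label{l:finite}
Up to scalars, $f$ has finitely many right factors.
\end{lem}

\begin{proof}
We may assume $\kk=\kb$. Fix $e$, write $\omega=uv$ with $|v|=e$, and let $R_{\le d}$ be the space of polynomials of degree at most $d$. The pairs
\[
([p],[h])\in\mathbb P(R_{\le n-e})\times\mathbb P(R_{\le e})\quad\text{with}\quad ph\in\kk f
\]
form a closed set. Since $R$ is a domain, $ph\neq0$ for each such pair, and therefore $p_u\ne0$ and $h_v\ne0$. So this projective algebraic set lies in an affine chart, and is thus finite.
\end{proof}

\begin{lem}\label{l:pair}
If $|\kk|>n^3$, then $f$ has a regular pair of size $n$ of the form $(t_0C,C)$ with $t_0\in\kk$. Given $\omega$, it can be found from $O(n^3)$ evaluations of $f$ and $f_{(n)}$.
\end{lem}

\begin{proof}
Index rows and columns by $\Z/n\Z$, and consider tuples $C$ whose entries vanish outside the positions $(i,i+1)$. For these, $f_{(n)}(C)$ is diagonal. Let $\omega=x_{j_1}\cdots x_{j_n}$. Let $C^i$ be the tuple that has, for $l=1,\dots,n$, a $1$ in position $(i+l-1,i+l)$ of its $j_l$-th matrix, and zeros elsewhere. The $i$-th diagonal entry of $f_{(n)}(C^i)$ is $f_\omega=1$.

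Interpolate $C^1,\dots,C^n$ by a polynomial curve $C(t)$ of degree less than $n$. Each diagonal entry of $f_{(n)}(C(t))$ is a nonzero polynomial of degree less than $n^2$. Hence one of any $n^3$ values of $t$ gives a tuple $C$ with $f_{(n)}(C)$ invertible. Then $\det f(tC)$ has degree $n^2$, so one of any $n^2+1$ scalars serves as $t_0$.
\end{proof}

\subsection{Realization theory}\label{ssec:real}
The following realization of $f^{-1}$ is an instance of Higman's linearization \cite{Hig40}. It is used only in proofs, so we do not minimize it, and it does not require $f(0)\ne0$.

Let $\pi\in R^\delta$ be the column of all words of length less than $n$. Define a $\delta\times\delta$ pencil $L=A_0-\sum_jA_jx_j$, with rows and columns indexed by these words, by
\[
(L\eta)_{1}=f(0)\,\eta_1+\sum_{j}\sum_{|w|<n}f_{x_jw}\,x_j\eta_w,\qquad\quad
(L\eta)_{x_jw}=\eta_{x_jw}-x_j\eta_w .
\]
For every left $R$-module $W$,
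\begin{equation}\label{e:kerL}
\{\eta\in W^\delta: L\eta=0\}=\{\pi\xi:\xi\in W,\ f\xi=0\}.
\end{equation}
In particular, $L$ is invertible over any skew field containing $R$. Since $L\pi=(f,0,\dots,0)^{\rm t}$, the first entry of $L^{-1}$ is $f^{-1}$.

Write $\coker L=R^{1\times\delta}/R^{1\times\delta}L$. The rows indexed by nonempty words eliminate all generators of this module but the first, and the remaining row becomes the relation $f$. Hence $\rho\mapsto\rho\pi$ induces an isomorphism $\coker L\cong R/Rf$.

A block triangular form of $L$ produces a factor of $f$. We need this principle, which underlies \cite{Coh06,HKV18,HKMV21,AJ22}, in the following form.

\begin{lem}\label{l:pencil}
Let $P,Q\subseteq\kk^\delta$ be subspaces of equal dimension with $A_jP\subseteq Q$ for $0\le j\le g$. Then $f$ has a right factor $h$ such that, for every left $R$-module $W$ and every $\xi\in W$ with $f\xi=0$,
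\[
h\xi=0\iff\pi\xi\in P\otimes W.
\]
\end{lem}

\begin{proof}
Let $P^\perp\subseteq\kk^{1\times\delta}$ be the annihilator of $P$. Let $J$ be the left ideal generated by $f$ and all $\lambda\pi$ with $\lambda\in P^\perp$. It suffices to show that $J$ is principal.

Let the columns of the $\delta\times\delta_1$ matrices $\Phi$ and $\Psi$ be bases of $P$ and $Q$. Then $L\Phi=\Psi L_1$ for a square pencil $L_1$. The map $\rho\mapsto\rho\Phi$ sends $R^{1\times\delta}$ onto $R^{1\times\delta_1}$, has kernel $RP^\perp$, and sends $R^{1\times\delta}L$ onto $R^{1\times\delta_1}L_1$. Therefore $R/J\cong\coker L_1$.

Over a skew field containing $R$, the matrix $L\Phi$ is injective on columns, so the square matrix $L_1$ is invertible. Thus $\rho\mapsto\rho L_1$ is injective, and there are exact sequences
\[
0\to J\to R\to R/J\to0,\qquad 0\to R^{\delta_1}\to R^{\delta_1}\to R/J\to0.
\]
Schanuel's lemma gives $J\oplus R^{\delta_1}\cong R^{\delta_1+1}$. As $J$ is free, it has rank one.
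\end{proof}

\section{Proof of Theorem \ref{t:closure}}\label{s:closure}

Substituting the transition matrices of an automaton into a circuit is a standard device \cite{AMS10}. A path automaton deletes a fixed prefix or suffix from each word, which suffices for homogeneous factors \cite{AJR18}. We add feedback edges that cancel the lower order terms of the cofactors.

For $g$-tuples $D_i=(D_{i,1},\dots,D_{i,g})$ of rectangular matrices of matching sizes, put
\[
p\langle D_1,\dots,D_d\rangle=\sum_{j_1,\dots,j_d}p_{x_{j_1}\cdots x_{j_d}}\,D_{1,j_1}\cdots D_{d,j_d}.
\]
With no arguments, this is the scalar $p(0)$.

\begin{lem}\label{l:extract}
Let $f=pqr$, $a=\deg p$ and $b=\deg r$. Let $N_{-a},\dots,N_b$ be positive integers with $N_{-a}=N_0=N_b=1$. For $-a\le i<b$, let $D_i$ be a tuple of $N_i\times N_{i+1}$ matrices over $\kk$, and assume
\[
p\langle D_{-a},\dots,D_{-1}\rangle=1=r\langle D_0,\dots,D_{b-1}\rangle .
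\]
Put $\lambda_i=p\langle D_{-a},\dots,D_{i-1}\rangle$ for $-a\le i<0$, and $\rho_i=r\langle D_i,\dots,D_{b-1}\rangle$ for $0<i\le b$. Define block matrices $Y_j$, with blocks indexed by $-a,\dots,b$, by
\begin{align*}
(Y_j)_{0,0}&=x_j, & (Y_j)_{-1,i}&=-D_{-1,j}\lambda_i\quad(-a\le i<0),\\
(Y_j)_{i,i+1}&=D_{i,j}\quad(-a\le i<b), & (Y_j)_{i,1}&=-\rho_iD_{0,j}\quad(0<i\le b),
\end{align*}
all other blocks being zero. Then the upper right entry of $f(Y)$ is $q$.
\end{lem}

\begin{proof}
We claim that the first row of $p(Y)$ is the unit vector at index $0$. If $a=0$, then $p=1$ and this is clear.

Let $a\ge1$. For a word $w=x_{j_1}\cdots x_{j_d}$ with $d\le a$, put $\gamma_w=D_{-a,j_1}\cdots D_{-a+d-1,j_d}$. If $d<a$, the first row of $w(Y)$ equals $\gamma_w$ in block $-a+d$ and vanishes elsewhere. If $d=a$, then $\gamma_w$ is a scalar. The first row then equals $\gamma_w$ in block $0$, equals $-\gamma_w\lambda_i$ in each block $i<0$, and vanishes in the blocks $i>0$. Multiplying by $p_w$ and summing over $w$ gives $1$ in block $0$ and $\lambda_i-\lambda_i=0$ in each block $i<0$. This proves the claim.

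Symmetrically, the last column of $r(Y)$ is the unit vector at index $0$. So the upper right entry of $p(Y)q(Y)r(Y)$ is $q(Y)_{0,0}$. The $Y_j$ are block upper triangular for the partition of the indices into negative, zero and positive ones. Hence $q(Y)_{0,0}=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closure}]
Write $f=pqr$ and choose words $u,v$ of maximal length in $p,r$. After rescaling the three factors, $p_u=r_v=1$. Apply Lemma \ref{l:extract} with all $N_i=1$, and with $D_{-a},\dots,D_{b-1}\in\kk^g$ the coordinate vectors that spell $uv$. This gives matrices $Y_j$ of size $a+b+1\le n+1$. Here the $\lambda_i$ are the coefficients of $p$ at the prefixes of $u$, and the $\rho_i$ are the coefficients of $r$ at the suffixes of $v$.

For (1), run the circuit or branching program on these matrices. For (3), note that a path through the indices visits $0$ in a single uninterrupted stretch. Hence the upper right entry of $w(Y)$ is a linear combination of contiguous subwords of $w$.

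For (2), let $\varphi$ be a formula with $s$ leaves. Write $\varphi_{kl}$, $1\le k\le l\le3$, for the blocks of $\varphi(Y)$ in the partition into negative, zero and positive indices. Then $\varphi_{11}$ and $\varphi_{33}$ are matrices over $\kk$, and $\varphi_{22}=\varphi$. We claim that, for every scalar row $\lambda$ and scalar column $\rho$, the polynomials $\lambda\varphi_{12}$ and $\varphi_{23}\rho$ have formulas with at most $s^2$ leaves, and $\lambda\varphi_{13}\rho$ has one with at most $s^3$ leaves.

For a leaf all three are scalars, and the induction step for a sum is clear. For a product,
\begin{align*}
\lambda(\varphi\psi)_{12}&=(\lambda\varphi_{11})\psi_{12}+(\lambda\varphi_{12})\,\psi,\\
(\varphi\psi)_{23}\rho&=\varphi\,(\psi_{23}\rho)+\varphi_{23}(\psi_{33}\rho),\\
\lambda(\varphi\psi)_{13}\rho&=(\lambda\varphi_{11})\psi_{13}\rho+(\lambda\varphi_{12})(\psi_{23}\rho)+\lambda\varphi_{13}(\psi_{33}\rho).
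\end{align*}
The vectors $\lambda\varphi_{11}$ and $\psi_{33}\rho$ are again scalar. If $\varphi$ and $\psi$ have $s_1$ and $s_2$ leaves, the claim follows from
\[
s_1^2+s_2^2+\max\{s_1,s_2\}\le(s_1+s_2)^2,\qquad s_1^3+s_2^3+s_1^2+s_2^2\le(s_1+s_2)^3 .
\]
The upper right entry of $f(Y)$ is of one of these three kinds, or is $f$ itself.
\end{proof}

Once $Y$ is known, these constructions produce $q$ in the format of $f$ in polynomial time. For formulas over $\Q$, the scalar vectors that occur are products of values of disjoint subformulas, so they have polynomial bit length.

\section{Proof of Theorem \ref{t:lattice} and algorithms: Theorem \ref{t:algo}}\label{s:main}

Throughout this section $\deg f=n\ge1$, the pair $(B,C)$ is regular of size $N$, and $V=\kk^{nN}$.

\subsection{Difference equations}
Let $W$ be the space of all sequences $\xi:\Z\to\kk^N$. A sequence $E=(E_i)_{i\in\Z}$ in $\mat N^g$ makes $W$ a left $R$-module, with $x_j$ acting by
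\[
(X^E_j\xi)(i)=B_j\xi(i)+E_{i,j}\,\xi(i+1).
\]
This is the two-sided infinite version of \eqref{e:bidiag}. For $p\in R$,
\begin{equation}\label{e:diff}
(p(X^E)\xi)(i)=\sum_{d=0}^{\deg p}p^{[d]}(E_i,\dots,E_{i+d-1})\,\xi(i+d).
\end{equation}
If $p$ is a word, $p^{[d]}(E_1,\dots,E_d)$ is a sum over all choices of $d$ of its letters. The chosen letters are evaluated at $E_1,\dots,E_d$ from left to right, and the others at $B$. In particular,
\begin{equation}\label{e:line}
p^{[0]}=p(B),\qquad\sum_dt^dp^{[d]}(C,\dots,C)=p(B+tC).
\end{equation}

Let $\sigma_i(\xi)=(\xi(i),\dots,\xi(i+n-1))\in V$. With $K_i$ as in \eqref{e:T},
\[
f(X^E)\xi=0\iff\sigma_i(\xi)=K_i\,\sigma_{i+1}(\xi)\ \text{ for all } i.
\]
So a solution on a right half-line always has a unique continuation to the left. We write $X^C$ when $E$ is the constant sequence $C$. Since $K_C$ is invertible, $\sigma_0$ is an isomorphism from $\ker f(X^C)$ onto $V$.

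The second part of the next lemma is the reason that short transfer matrices suffice.

\begin{lem}\label{l:long}
Let $m\ge n$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Each entry of $T(E_1,\dots,E_m)$ is a linear combination of products that contain exactly one entry from each of $E_1,\dots,E_m$, in this order. Consequently $T$ is multilinear, and the transfer algebra over an extension field $\kk'$ is $\cT\otimes\kk'$.
\item $T(E_1,\dots,E_m)\in\cT$ for all $E_1,\dots,E_m\in\mat N^g$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The transfer matrix expresses the values $\xi(i)$ of a solution, $2-n\le i\le1$, through the values $\xi(i')$, $m+1\le i'\le m+n$. Unwinding the recursion, the corresponding block is the sum of the ordered products
\[
\prod_{l=1}^{k}\Big(-f(B)^{-1}f^{[i_l-i_{l-1}]}(E_{i_{l-1}},\dots,E_{i_l-1})\Big)
\]
over all chains $i=i_0<\dots<i_k=i'$ with $i_{k-1}\le m$. Each product uses $E_i,\dots,E_{i'-1}$ once and in order. These include $E_1,\dots,E_m$, and the others equal $C$.

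(2) By (1) we may assume that $\kk$ is infinite. Split \eqref{e:T} as $\Pi\,\Sigma_m$, where $\Pi=K_{2-n}\cdots K_1$ and $\Sigma_m=K_2\cdots K_m$. Then $T(E_2,\dots,E_m)=\Pi'\Sigma_m$, where
\[
\Pi'=K(C,\dots,C,E_2)\cdots K(C,E_2,\dots,E_n)
\]
has $n-1$ factors. Both $\Pi$ and $\Pi'$ depend only on $E_1,\dots,E_n$. Comparing these two splittings with the ones for $m=n$ gives
\begin{equation}\label{e:splice}
T(E_1,\dots,E_m)=T(E_1,\dots,E_n)\;T(E_2,\dots,E_n)^{-1}\;T(E_2,\dots,E_m)
\end{equation}
whenever the inverse exists. It exists when all $E_i=C$, and hence on a Zariski dense set.

A unital matrix algebra contains the inverses of its invertible elements. Thus $T(E_2,\dots,E_n)=T(E_2,\dots,E_n,C)K_C^{-1}$ lies in $\cT$, and so does its inverse when it exists. By \eqref{e:splice} and induction on $m$, the polynomial map $T(E_1,\dots,E_m)$ takes values in the subspace $\cT$ on a dense set. Therefore it does so everywhere.
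\end{proof}

\subsection{Proof of Theorem \ref{t:lattice}}\label{ssec:pf}
For a right factor $h$ of degree $e$, define
\[
U_h=\sigma_0\big(\ker h(X^C)\big)\subseteq V .
\]
The matrices $h(B)$ and $h_{(e)}(C)$ are invertible, being factors of $f(B)$ and $f_{(n)}(C)$. They are the extreme coefficients of the recursion $h(X^C)\xi=0$. So any $e$ consecutive values of a solution may be prescribed freely, and they determine it. Since $\ker h(X^C)\subseteq\ker f(X^C)$, it follows that $\dim U_h=eN$.

\smallskip
\noindent\emph{$U_h$ is invariant.}
The space $\ker h(X^C)$ is translation invariant, so $K_CU_h=U_h$. Let $y\in U_h$, and let $E_i=C$ for $i\notin[1,n]$. Take the solution of $h(X^C)\xi=0$ with $\sigma_{n+1}(\xi)=y$. Keep its values for $i>n$, and recompute those for $i\le n$ so that $h(X^E)\xi=0$. This is possible because $h(B)$ is invertible. Then $f(X^E)\xi=0$, and therefore $\sigma_{2-n}(\xi)=T(E_1,\dots,E_n)y$.

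The equations of $h(X^E)\xi=0$ that involve only values $\xi(i)$ with $i\le1$ coincide with those of $h(X^C)\xi=0$. Hence $\xi|_{i\le1}$ extends to an element of $\ker h(X^C)$. It follows that $\sigma_{2-n}(\xi)\in U_h$.

\smallskip
\noindent\emph{Inclusions.}
If $h'\in Rh$, then clearly $U_h\subseteq U_{h'}$. Conversely, suppose $U_h\subseteq U_{h'}$. Since $f\in Rh\cap Rh'$, we have $Rh+Rh'=Rh''$ for some $h''$ by \eqref{e:bezout}. Every element of $\ker h(X^C)$ is annihilated by $h$ and $h'$, and hence by $h''$. So $U_h\subseteq U_{h''}$ and $\deg h\le\deg h''$. As $h\in Rh''$, this forces $Rh=Rh''$, and thus $h'\in Rh$. In particular, $U_h$ determines $h$ up to a scalar.

\smallskip
\noindent\emph{An invariant subspace triangularizes the pencil.}
Let $U\subseteq V$ be $\cT$-invariant. Let $\cS$ be the set of pairs $(E,\xi)$ such that
\[
E_i=C\text{ for all but finitely many }i,\qquad f(X^E)\xi=0,\qquad\sigma_i(\xi)\in U\text{ for }i\gg0 .
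\]
This set is translation invariant. By Lemma \ref{l:long}(2), every pair in $\cS$ also satisfies
\begin{equation}\label{e:left}
\sigma_i(\xi)\in U\quad\text{for } i\ll0 .
\end{equation}

Take $L$ and $\pi$ from Subsection \ref{ssec:real}. By \eqref{e:kerL}, the matrix $L(B)=A_0\otimes I-\sum_jA_j\otimes B_j$ is invertible. For $D\in\mat N^g$ put
\[
A(D)=\sum_{j=1}^gA_j\otimes D_j,\qquad G(D)=L(B)^{-1}A(D).
\]
These are the coefficients of the monic pencil obtained by recentering $L$ at the matrix point $B$, a device used in \cite{HKV22}. To a solution of $f(X^E)\xi=0$ associate $\eta=\pi(X^E)\xi$, viewed as a sequence in $\kk^\delta\otimes\kk^N$. The words in $\pi$ have length less than $n$, so $\eta(i)$ depends only on $\sigma_i(\xi)$ and $E_i,\dots,E_{i+n-2}$. The equation $L(X^E)\eta=0$ reads
\begin{equation}\label{e:state}
\eta(i)=G(E_i)\,\eta(i+1).
\end{equation}

Let $M$ be the span of the vectors $\eta(0)$ for $(E,\xi)\in\cS$. By translation, it is also the span of the vectors $\eta(1)$. We claim that
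\begin{equation}\label{e:M}
M=\sum_{D\in\mat N^g}G(D)M .
\end{equation}
The inclusion $\subseteq$ follows from \eqref{e:state}. For the other, take $(E,\xi)\in\cS$, replace $E_0$ by $D$, and recompute $\xi(i)$ for $i\le0$. The new pair lies in $\cS$ and has the same $\eta(1)$. Its $\eta(0)$ is $G(D)\eta(1)$, which proves the claim.

The span of $(I\otimes\mat N)M$ equals $P\otimes\kk^N$ for a subspace $P\subseteq\kk^\delta$. Put $Q=\sum_{j\ge1}A_jP$. By \eqref{e:M},
\[
L(B)M=\sum_DA(D)M=Q\otimes\kk^N .
\]
Since $A_0\otimes I=L(B)+A(B)$, we get $(A_0\otimes I)M\subseteq Q\otimes\kk^N$, and hence $A_0P\subseteq Q$. Consequently
\[
L(B)(P\otimes\kk^N)\subseteq Q\otimes\kk^N=L(B)M.
\]
As $L(B)$ is invertible, $M=P\otimes\kk^N$ and $\dim P=\dim Q$. Lemma \ref{l:pencil} now provides a right factor $h$ such that, for $\xi\in\ker f(X^C)$,
\begin{equation}\label{e:crit}
h(X^C)\xi=0\iff\eta(i)\in M\text{ for all } i .
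\end{equation}

\smallskip
\noindent\emph{This factor satisfies $U_h=U$.}
If $\xi\in\ker f(X^C)$ and $\sigma_0(\xi)\in U$, then $\sigma_i(\xi)=K_C^{-i}\sigma_0(\xi)\in U$ for all $i$. So $(C,\xi)$ and all its translates lie in $\cS$, and $h(X^C)\xi=0$ by \eqref{e:crit}. Thus $U\subseteq U_h$.

Define a linear map $\iota:V\to\kk^\delta\otimes\kk^N$ by $\iota(\sigma_0(\xi))=\eta(0)$ for $\xi\in\ker f(X^C)$. Then $\iota K_C=G(C)\iota$ by \eqref{e:state}, and $\iota(U_h)\subseteq M$ by \eqref{e:crit}. The map $\iota$ is injective. Indeed, if $\eta(0)=0$, then $\eta(i)=0$ for all $i\le0$. Since $\xi$ is a component of $\eta$, this gives $\sigma_{1-n}(\xi)=0$, and so $\xi=0$.

Consider a vector $\eta(0)$ coming from $(E,\xi)\in\cS$. Replacing $E_i$ by $C$ for $i<0$, and recomputing $\xi$ there, does not change it. After this replacement, \eqref{e:state} and \eqref{e:left} give
\[
G(C)^l\eta(0)=\eta(-l)=\iota(\sigma_{-l}(\xi))\in\iota(U)\qquad\text{for } l\gg0 .
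\]
Finitely many such vectors span $M$, so $G(C)^lM\subseteq\iota(U)$ for some $l$. Therefore
\[
\iota(U_h)=\iota(K_C^lU_h)=G(C)^l\iota(U_h)\subseteq\iota(U),
\]
and $U_h\subseteq U$.

This establishes the bijection. The assertion about $\kb$ follows from Lemma \ref{l:long}(1) and Burnside's theorem on irreducible matrix algebras. \qed

\begin{cor}\label{c:free}
Over every extension field of $\kk$, the module $V$ has length at most $n$ and has no subquotient of the form $S\oplus S$ with $S\ne0$.
\end{cor}

\begin{proof}
By Theorem \ref{t:lattice}, the dimension of each submodule is a multiple of $N$, which bounds the length. Over an algebraically closed extension, $S\oplus S$ has infinitely many submodules, namely the graphs of the scalar maps. This contradicts Theorem \ref{t:lattice} and Lemma \ref{l:finite}.
\end{proof}

\subsection{Finding a composition series}
From now on $\kk$ is $\Q$ or a finite field with more than $n^3$ elements, and $N=n$. The techniques in the next proof are those of Friedl and R\'onyai \cite{FR85,Ron90}. Over $\Q$ they stop, in general, at the isotypic components. Corollary \ref{c:free} makes these components simple.

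\begin{lem}\label{l:series}
Given a basis of $\cT$, a composition series of $V$ can be computed in deterministic polynomial time, using univariate factorization over $\kk$.
\end{lem}

\begin{proof}
First compute the radical $\cJ$ of $\cT$. Over $\Q$, Dickson's criterion gives
\[
\cJ=\{a\in\cT:\tr(ab)=0\text{ for all }b\in\cT\}.
\]
Over a finite field, the radical of a matrix algebra is computable in deterministic polynomial time by \cite{Ron90}. For each $i\le n$, select a basis of $\cJ^iV$ among the products of $i$ basis elements of $\cJ$ with a coordinate vector, working inductively in $i$. It remains to split each nonzero semisimple layer $H=\cJ^iV/\cJ^{i+1}V$ into simple modules.

Compute a basis $c_1,\dots,c_m$ of $\cC=\End_{\cT}(H)$ by solving a linear system. Since $\kk$ is perfect, $H\otimes\kb$ is semisimple. By Corollary \ref{c:free}, it is a sum of at most $n$ pairwise nonisomorphic simple modules. Hence $\cC\otimes\kb\cong\kb^{\,m}$ as algebras, with $m\le n$.

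Two distinct characters of $\cC$ agree on $c=\sum_k\theta^{k-1}c_k$ for at most $m-1$ values of $\theta$. So among any $n^3$ values of $\theta$ we find one for which the minimal polynomial of $c$ has degree $m$. This polynomial is separable, and $\cC=\kk[c]$. Factor it into irreducibles $\mu_l$. Then $H$ is the direct sum of the submodules $\ker\mu_l(c)$. Each of them is semisimple and has the field $\kk[t]/(\mu_l)$ as its endomorphism ring, so it is simple.

The layers are treated independently, each by a bounded number of successive linear algebra and factorization steps. So over $\Q$ all numbers have polynomial bit length.
\end{proof}

\subsection{Finding a complete factorization}\label{ssec:algo}
Lists and formulas are first converted to branching programs of polynomial size \cite{Nis91}. Each of the other three formats is closed, at polynomial cost, under the following operations:
\begin{enumerate}[label={\rm(\alph*)}]
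\item passing from $\varphi$ to an entry of $\varphi(Y)$, where $Y$ is a tuple of matrices with affine linear entries, possibly in new variables;
\item forming linear combinations of given polynomials, and entries of products of matrices of given polynomials.
\end{enumerate}
The algorithm nests these operations only a bounded number of times. Values of the resulting polynomials at matrices over $\kk$ are computed from values of $f$.

Computing $f(X)$ needs comment only for circuits over $\Q$, whose intermediate values may be huge. Let $\Delta$ be a common denominator of $X$ and the scalars in the circuit. Then $\kappa\Delta^nf(X)$ is an integer matrix whose entries are less than $2^b$ in absolute value, for an explicit $b$ of polynomial size. It is found by running the circuit modulo $2^{b+1}\Delta+1$.

An identity test also finds words. For a word $u$ and $e\ge0$, the polynomial
\begin{equation}\label{e:slice}
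\varphi_{u,e}=\sum_{|w|=e}\varphi_{uw}\,w
\end{equation}
arises from $\varphi$ by operation (a). Namely, it is the upper right entry of $\varphi(Y)$ for superdiagonal matrices $Y_j$ of size $|u|+e+1$. The first $|u|$ superdiagonal entries of $Y_j$ indicate the positions of $x_j$ in $u$, and the last $e$ equal $x_j$. Testing $\varphi_{1,e}$ for all $e$ up to a degree bound determines $\deg\varphi$. Extending $u$ one letter at a time then gives a top word. Any coefficient $\varphi_u=\varphi_{u,0}$ is obtained by an evaluation.

\subsubsection{Algorithm}\mbox{}

{\bf Step 1.} Find $\deg f$, and stop if $f$ is constant. Otherwise replace $n$ by $\deg f$, find a top word $\omega$, and scale so that $f_\omega=1$. Find a regular pair $(B,C)=(t_0C,C)$ of size $n$ by Lemma \ref{l:pair}. Over $\Q$, use the smallest nonnegative integers as nodes and trial values.

{\bf Step 2.} Compute a basis of $\cT$. Let $(\varepsilon_\nu)$ be the standard basis of $\mat n^g$, let $z_\nu$ be new free variables, and put $Z=\sum_\nu\varepsilon_\nu z_\nu$. The entries of
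\[
\mathbf T=T(Z,\dots,Z)\qquad(n\text{ arguments})
\]
arise from $f$ by (a) and (b). By the expansion in Lemma \ref{l:long}(1), $\mathbf T$ is homogeneous of degree $n$, and its coefficient at $z_{\nu_1}\cdots z_{\nu_n}$ is $T(\varepsilon_{\nu_1},\dots,\varepsilon_{\nu_n})$. So the coefficients of $\mathbf T$ span the same space as the transfer matrices with $n$ arguments.

Maintain a linearly independent set of these coefficients, initially empty. Compute a basis of the linear functionals $\psi$ on $\mat{n^2}$ that vanish on the set, and test each $\psi(\mathbf T)$. If all are zero, the set spans every coefficient. Otherwise find a word occurring in some $\psi(\mathbf T)$, and add the corresponding coefficient of $\mathbf T$ to the set. At most $n^4$ additions occur.

The final set and $K_C$ generate $\cT$. Starting from $I$, multiply by generators and keep the products that enlarge the span. This gives a basis of $\cT$ consisting of products of at most $n^4$ generators.

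{\bf Step 3.} Compute a composition series $0=U_0\subset\dots\subset U_\ell=V$ by Lemma \ref{l:series}. By Theorem \ref{t:lattice}, $U_i=U_{h_i}$ for normalized right factors $h_i$ with
\[
h_0=1,\qquad h_\ell=f,\qquad h_i=q_ih_{i-1}.
\]
A proper factorization of $q_i$ would give an invariant subspace strictly between $U_{i-1}$ and $U_i$. Hence $f=q_\ell\cdots q_1$ is a complete factorization. Write $f=p_ih_i$. So far only the spaces $U_i$ have been computed.

{\bf Step 4.} For $0<i<\ell$, recover $h=h_i$ and $p=p_i$ from $U_i$. Their degrees are $e=(\dim U_i)/n$ and $a=n-e$. Write $h(B+tC)=\sum_dH_dt^d$. The leading coefficient $H_e=h_{(e)}(C)$ is computed from \eqref{e:top} and \eqref{e:slice}. On $U_h$ the coordinates $\xi(0),\dots,\xi(e-1)$ are free, and by \eqref{e:diff} and \eqref{e:line},
\[
\xi(e)=-\sum_{d<e}H_e^{-1}H_d\,\xi(d).
\]
So a basis of $U_h$ determines all $H_d$ through a linear system. Since $B=t_0C$, we obtain $h(tC)$. Dividing $f(tC)$ by it on the right gives $p(tC)$. Thus all matrices $h_{(d)}(C)$ and $p_{(d)}(C)$ are known.

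Choose a row $\alpha$ and a column $\gamma$ with $\alpha\,p_{(a)}(C)\,\gamma=1$. Take $a$ copies of $C$, multiply the first by $\alpha$ on the left and the last by $\gamma$ on the right, and call the results $D_{-a},\dots,D_{-1}$. Apply Lemma \ref{l:extract} to $f=p\cdot h\cdot1$. The rows it requires are $p(0)$ and $\alpha\,p_{(d)}(C)$ for $0<d<a$, all of which are known. So $h$ arises from $f$ by an explicit operation (a). Symmetrically, so does $p$, using $f=1\cdot p\cdot h$.

{\bf Step 5.} Compute the coefficients of each $p_i$ at the prefixes of $\omega$, and of each $h_i$ at the suffixes of $\omega$. For $i=0$ and $i=\ell$ these polynomials are $1$ and $f$. Apply the proof of Theorem \ref{t:closure} to $f=p_i\,q_i\,h_{i-1}$, taking for $u$ and $v$ a prefix and a suffix of $\omega$. The matrices $Y_j$ there are built from exactly the computed coefficients. This yields each $q_i$ in the format of the input.

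\begin{proof}[Proof of Theorem \ref{t:algo} for $|\kk|>n^3$]
Correctness was shown along with the steps, and each step uses polynomially many field operations and subroutine calls. It remains to bound bit lengths over $\Q$. The tuples $B$ and $C$ have polynomial bit length. Every coefficient of $\mathbf T$ is a product of $2n-1$ companion matrices formed from $B$, $C$ and the $\varepsilon_\nu$. Its bit length is therefore bounded by one polynomial, regardless of the round of Step 2 in which it appears. In each round the functionals are computed directly from these coefficients. The basis of $\cT$ consists of products of polynomial length. Step 3 is covered by Lemma \ref{l:series}. Steps 4 and 5 work directly from $f$ and the $U_i$, with no recursion in $i$. Hence all numbers have polynomial bit length.
\end{proof}

\subsection{Proof of Corollary \ref{c:main}}\label{ssec:cor}
Univariate polynomials over $\Q$ can be factored in deterministic polynomial time \cite{LLL82}. Over a finite field they can be factored in randomized polynomial time, and deterministically if the time may depend polynomially on the characteristic \cite{Ber70}. So only the identity tests need attention.

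(1) By the theorem of Raz and Shpilka \cite{RS05}, whether a noncommutative branching program computes zero can be decided in deterministic polynomial time.

(2) We use the standard randomized test; compare \cite{BW05}. Each polynomial $\varphi$ tested by the algorithm is homogeneous of some degree $d\le n$. For tuples of scalars $D_1,\dots,D_d$, the number $\varphi\langle D_1,\dots,D_d\rangle$ is an entry of $\varphi$ evaluated at superdiagonal matrices. It is a commutative polynomial of degree $d$ in the entries of the $D_i$, with the same coefficients as $\varphi$.

Choose these entries at random from a set of more than $n^3$ scalars. For small fields, take them in the extension of Appendix \ref{s:small}. By the Schwartz--Zippel lemma, a nonzero $\varphi$ is detected with probability at least $1/2$. Polynomially many repetitions make the probability that any test fails exponentially small.

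(3) One direction is Theorem \ref{t:algo}. The tested circuits meet our input convention. They have degree at most $n$ and coefficients of polynomial bit length. Moreover, if $\Delta$ is a common denominator of $f$, $B$, $C$, $f(B)^{-1}$ and $\psi$, then a power $\Delta^{O(n^2)}$ clears their denominators.

For the converse we adapt an observation from \cite{SV10}: for new variables $y,z$, the polynomial $f+yz$ is an atom if and only if $f\ne0$. For $f=0$ it clearly factors. Suppose $f+yz=pq$ with $p,q$ nonconstant, and grade by the degree in $y,z$. The leading parts of $p$ and $q$ have product $yz$. Neither is a scalar, since otherwise $p$ or $q$ would be constant. After rescaling, $p=y+p_0$ and $q=z+q_0$ with $p_0,q_0\in R$. Then $yq_0+p_0z=0$, so $p_0=q_0=0$ and $f=0$. \qed

\section{Examples}\label{s:exa}

In this section $\kk=\Q$ and the variables are $x,y$.

\subsection{Transfer matrices remove spurious factors}
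Let $f=1-xy$, with the regular pair $B=(0,0)$, $C=(1,1)$ of size one. For $E_i=(a_i,b_i)$,
\[
K(E_1,E_2)=\begin{pmatrix}0&a_1b_2\\1&0\end{pmatrix},\qquad
T(E_1,E_2)=\begin{pmatrix}0&b_1a_2\\a_1b_2&0\end{pmatrix}.
\]
The matrix $K_C$ has two invariant lines, reflecting $f(tC)=(1-t)(1+t)$. The transfer matrices generate $\operatorname M_2(\Q)$, so $f$ is an atom over $\overline\Q$.

\subsection{A polynomial with two complete factorizations}
Let $f=x+xyx$, $B=(1,0)$ and $C=(1,1)$. Then $K_C$ is a companion matrix of $(t+1)(t^2+t+1)$, so it has exactly four rational invariant subspaces. By Theorem \ref{t:lattice}, the evident right factors $1$, $x$, $1+yx$ and $f$ are the only ones up to scalars. The two composition series correspond to $x(1+yx)$ and $(1+xy)x$.

\subsection{A small circuit with no small realization}
Let $r_0=1$ and $r_{m+1}=xr_mx+yr_my$. Thus $r_m$ is the sum of the palindromes of length $2m$, as in \cite{Nis91}. The polynomial $f=1-r_m$ has a circuit of size $O(m)$. The coefficients of $f^{-1}$ at the words $uv$ with $|u|=|v|=m$ form a permutation matrix of size $2^m$. Hence every monic realization of $f^{-1}$ has size at least $2^m$. Our algorithm works instead with a transfer algebra of matrices of size $4m^2$.

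\subsection{Matrix polynomials are harder}
Let $A_1,A_2\in\operatorname M_4(\Q)$ be the left multiplications by the standard generators of a rational quaternion algebra. The pencil $I-A_1x-A_2y$ has a proper nonzero rational invariant subspace exactly when the algebra splits. Such pencils underlie the hardness result in \cite{AJ23}. Over $\overline\Q$ their modules have the form $S\oplus S$. By Corollary \ref{c:free}, no such module occurs in the condensed module of a scalar polynomial.

\appendix

\section{Modification of the algorithm: small finite fields}\label{s:small}

Suppose $|\kk|\le n^3$, where $n$ is the given degree bound. Let $m$ be the least prime exceeding $\max\{n,10\}$, and let $\kk'$ be the extension of $\kk$ of degree $m$. Then $|\kk'|\ge2^m>n^3$. The characteristic is at most $n^3$. Hence $\kk'$ can be constructed \cite{Sho90}, and univariate polynomials over it can be factored \cite{Ber70}, in deterministic polynomial time. Replacing scalars by their matrices in the regular representation $\kk'\to\mat m$ reduces evaluations and identity tests over $\kk'$ to those over $\kk$. So the algorithm can be run over $\kk'$.

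\begin{lem}\label{l:descent}
Let $f\in R$ be nonconstant of degree at most $n$, with top word $\omega$ and $f_\omega=1$. Every normalized right factor of $f$ over $\kk'$ has coefficients in $\kk$.
\end{lem}

\begin{proof}
By Theorem \ref{t:lattice} over $\kk'$, the normalized right factors that are atoms correspond to the simple submodules of the condensed module. By Corollary \ref{c:free}, these submodules are pairwise nonisomorphic. So their sum is direct, and there are at most $n$ of them. The Galois group of $\kk'/\kk$ permutes the corresponding atoms. It has prime order $m>n$, so it fixes each one.

Write a nonconstant normalized right factor as $h=h'q$, with $q$ a normalized atom. Then $q\in R$. The polynomial $f'$ with $f=f'q$ is unique, so it is fixed by the Galois group as well. Finally, $h'$ is a normalized right factor of $f'$ with respect to the appropriate prefix of $\omega$. Induction on the degree gives $h'\in R$.
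\end{proof}

By Lemma \ref{l:descent}, the polynomials $p_i$, $h_i$ and $q_i$ found over $\kk'$ lie in $R$. The $q_i$ are atoms over $\kk'$, and hence over $\kk$. The coefficients computed in Step 5 lie in $\kk$, so the output is defined over $\kk$. This completes the proof of Theorem \ref{t:algo}.

\end{document}
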